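# Existence and uniqueness of the bivariant Chern class over singular bases

Claude

*Autonomous unpublished manuscript*

**Abstract.** Fulton and MacPherson asked whether the Chern–Schwartz–MacPherson class extends uniquely to a Grothendieck transformation from bivariant constructible functions to bivariant homology. We prove that it does, with integer coefficients, for all morphisms of embeddable (for instance quasi-projective) complex algebraic varieties. Uniqueness also holds with coefficients in any field, but fails with coefficients in $\mathbb Z[i]$.

## 1. Introduction

A *variety* is a reduced separated scheme of finite type over $\mathbb C$ that admits a closed embedding in a smooth one. Fibre products carry the reduced structure. We write $F(X)$ for the group of constructible functions, and $\alpha_y$ for the restriction of $\alpha$ to a fibre $X_y$.

The *local Euler condition* for $\alpha\in F(X)$ and $f:X\to Y$ is
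$$\alpha(x)=\chi(B_\epsilon(x)\cap X_y;\alpha)\quad\text{for small }\epsilon\text{ and }y\text{ close to }f(x).\tag{1}$$
We let $y$ approach $f(x)$ along arbitrary curves. Precisely, for a morphism $X\to C$ to a smooth curve and $x\in X_o$, put
$$\psi_o\alpha(x)=\chi(B_\epsilon(x)\cap X_t;\alpha),\qquad 0<|t-o|\ll\epsilon\ll1 .$$
Then $\mathbb F(X\to Y)$ consists of the $\alpha$ that satisfy $\psi_o\alpha=\alpha_o$ for all $o$, after every base change to a smooth curve. The operations are pull-back, proper push-forward and the product $\alpha\bullet\beta=\alpha\cdot f^*\beta$. For smooth $f$, we write $1_f$ for the constant function $1$.

One can also read (1) *uniformly*: for every local embedding and every small $\epsilon$, it should hold for all $y$ in a neighbourhood of $f(x)$. This gives a subgroup $\mathbb F^u\subset\mathbb F$, which turns out not to be closed under products (§7). Our theorem covers both readings.

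Let $\mathbb H$ be integral bivariant homology [FM]. A *bivariant Chern class* is a Grothendieck transformation $\gamma:\mathbb F\to\mathbb H$ with $\gamma(1_{X\to pt})=c(TX)\cap[X]$ for smooth $X$.

### Previous results

- Brasselet [B] proved existence for cellular morphisms of embeddable analytic varieties. Sabbah [Sa2] gave a conormal construction, which Zhou [Z] compared with Brasselet's over smooth curves.
- Yokura [Y] proved uniqueness for smooth targets. This was extended to homology manifold targets in [S1] and [BSY].
- Ernström and Yokura [EY] treated a version with values in operational Chow groups.
- For arbitrary targets, Brasselet, Schürmann and Yokura [BSY, Theorem 5.7] obtained a unique transformation $\widetilde\gamma:\widetilde{\mathbb F}\to\widetilde{\mathbb H}$ after changing both theories. Here $\widetilde{\mathbb F}$ is defined by requiring a Riemann–Roch formula, and it was not known to contain $\mathbb F$. The theory $\widetilde{\mathbb H}$ is a subquotient of $\mathbb H$, in which a class $B$ is set to zero if all products $g^*B\bullet c_*(\beta)$ vanish.

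That quotient loses information. For example, the generator of $H^1$ of a nodal cubic pulls back to zero on every smooth variety, so it vanishes in $\widetilde{\mathbb H}$. To my knowledge, both existence and uniqueness for $\mathbb F\to\mathbb H$ have remained open.

### New results

**Theorem A.** *There is exactly one bivariant Chern class $\gamma:\mathbb F\to\mathbb H$ on the category of varieties. It satisfies $\gamma(1_f)=c(T_f)\bullet[f]$ for every smooth morphism $f$.*

*Its restriction to $\mathbb F^u$ is the only normalized family of homomorphisms on $\mathbb F^u$ that commutes with the three operations whenever their result lies in $\mathbb F^u$.*

**Theorem B.** *The bivariant Chern class is also unique with coefficients in any field. It is not unique with coefficients in $\mathbb Z[i]$.*

Theorem A gives $c_*(g^*\alpha\bullet\beta)=g^*\gamma(\alpha)\bullet c_*(\beta)$. Hence $\mathbb F\subset\widetilde{\mathbb F}$ for every morphism, and $\widetilde\gamma|_{\mathbb F}$ lifts uniquely to a Grothendieck transformation into $\mathbb H$.

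Non-algebraic analytic spaces are not treated. Uniqueness concerns transformations defined on all morphisms, so we do not claim a comparison with Brasselet's cellular class over singular targets.

The construction uses relative conormal cycles, following Sabbah, and the $\mathbb C^*$-equivariant description of Chern classes that goes back to Ginzburg. A polar decomposition (§4) reduces both multiplicativity and uniqueness to quasi-finite maps. Uniqueness is then reduced to symmetric powers and deduced from the structure of the Steenrod algebra.

## 2. Tools

Throughout, $M$ and $N$ are smooth of pure dimensions $m$ and $n$, and $X\subset Y\times M$ denotes a closed embedding over $Y$. Every morphism $X\to Y$ has such an embedding.

We use resolution of singularities and flattening by blow-up [RG]. We also use the Jouanolou–Thomason theorem [W, Proposition 4.4]: every smooth variety $N$ has a vector bundle torsor $J\to N$ with $J$ affine.

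### 2.1 Bivariant homology

By [FM, §§3.1, 7.3],
$$\mathbb H^i(X\xrightarrow{f}Y)=\operatorname{Hom}(Rf_!\mathbb Z_X,\mathbb Z_Y[i])=H^{i+2m}_X(Y\times M).\tag{2}$$
The second identification is invariant under automorphisms of $Y\times M$ over $Y$. The theory is skew-commutative. A smooth morphism $p$ has an orientation $[p]$, and right multiplication by $[p]$ is bijective. If $p$ is a vector bundle torsor, left multiplication by $[p]$ is bijective too.

**Lemma 2.1.** *Let $\lambda:\Lambda\to Y$ have fibres of dimension $\le m$.*

1. *A class $\zeta\in\mathbb H^{-2m}(\Lambda\to Y)$ is determined by its fibres $\zeta_y$, which are $m$-cycles on $\Lambda_y$. Call a family of $m$-cycles* continuous *if it comes from such a class.*
2. *Continuity can be checked locally on $Y$, or after a proper surjective base change.*
3. *If $Y$ is smooth of pure dimension $b$, such classes are the $(m+b)$-cycles on $\Lambda$, and $\zeta_y$ is the intersection with the fibre.*
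4. *Removing from $\Lambda$ a closed subset with fibres of dimension $<m$ does not change $\mathbb H^{-2m}(\Lambda\to Y)$.*

*Proof.* Since $R^i\lambda_!\mathbb Z=0$ for $i>2m$, the group equals $\operatorname{Hom}(R^{2m}\lambda_!\mathbb Z,\mathbb Z_Y)$. This gives 1 and 4.

A family of maps on stalks is a sheaf map exactly when it sends local sections to locally constant functions. This gives 2, because a proper surjection is a quotient map.

For 3, multiply by $[Y]$ and use the compatibility of the cycle map with refined intersections [F, §19.2]. ∎

This is a topological form of the relative cycles of Suslin and Voevodsky; compare [A].

### 2.2 Nearby functions

We use three standard facts (see [MS]).

- The operation $\psi_o$ commutes with proper push-forward.
- For a semialgebraic open subset $U$ of a complex variety, $\chi(U;\alpha)$ equals its compactly supported version. So Fubini's theorem applies to it.
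- In the definition of $\psi_o\alpha(x)$, the balls may be replaced by the sets $\{\rho<\epsilon\}$. Here $\rho\ge0$ is any continuous semialgebraic function near $x$ whose only zero on $X_o$ is $x$.

The last fact follows from Hardt triviality, since any two such systems of sets are mutually cofinal on nearby fibres. It implies $\mathbb F^u\subset\mathbb F$. The first fact shows that $\mathbb F$ is stable under proper push-forward. Stability under pull-back is clear.

### 2.3 Characteristic cycles

A conic constructible subset of $T^*M$ is *isotropic* if the canonical $1$-form vanishes on its smooth part. It then has dimension $\le m$, and the $m$-dimensional components of its closure are conormal varieties. Isotropy passes to conic constructible subsets and is preserved by cotangent correspondences.

We use the following results; see [KS, Chapters VIII–IX], [Sa1], [S2] and [MS, §3].

**(C1)** The rule $CC(\mathrm{Eu}_Z)=(-1)^{\dim Z}[T^*_ZM]$ defines an isomorphism from $F(M)$ to the group of conic Lagrangian cycles. It is local in the classical topology and respects exterior products.

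**(C2)** Let $\phi:M\to M'$ be smooth of relative dimension $r$, with correspondence $T^*M\xleftarrow{i}\phi^*T^*M'\xrightarrow{\tilde\phi}T^*M'$. Then
$$CC(\phi^*\beta)=(-1)^ri_*\tilde\phi^*CC(\beta).$$
If $\phi$ is proper on the closed support of $\alpha$, then $CC(\phi_*\alpha)=\tilde\phi_*i^!CC(\alpha)$, with $i^!$ the refined Gysin map.

**(C3)** Let $B$ be smooth of pure dimension $b$, and let $\alpha$ be constructible on an open subset of $B\times M$. Suppose that $|CC(\alpha)|$ contains no nonzero covector pulled back from $B$. Then $q:T^*(B\times M)\to B\times T^*M$ is finite on $|CC(\alpha)|$ over that open set, and
$$CC(\alpha_y)=(-1)^b(q_*CC(\alpha))_y\quad\text{for all }y\in B.$$

**(C4)** Let $C$ be a smooth connected curve and $\alpha\in F(C\times M)$. Let $\zeta$ be a cycle on $C\times T^*M$ whose components dominate $C$, with $\zeta_t=CC(\alpha_t)$ for general $t$. Then $\zeta_o=CC(\psi_o\alpha)$ for every $o$. Also, a flat limit of conic Lagrangian varieties is conic Lagrangian.

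**(C5)** Let $U\subset M$ be classically open. Let $\rho:U\to[0,r)$ be real analytic and proper on the closed support of $\alpha$. Suppose that $\epsilon<r$ and that the section $\partial\rho$ avoids $|CC(\alpha)|$ over $\{\rho=\epsilon\}$. Then $\chi(\{\rho<\epsilon\};\alpha)$ is the intersection number of $\partial\rho$ with $CC(\alpha)$ over $\{\rho<\epsilon\}$.

We record one consequence.

**(G)** *For $Y$ irreducible and $\alpha\in F(Y\times M)$, there is a smooth dense open $Y^\circ\subset Y$ over which $CC(\alpha_y)$ is the fibre of a cycle $\sum n_i[\Lambda_i]$. The $\Lambda_i$ are flat over $Y^\circ$, and $|CC(\alpha_y)|=\bigcup_i(\Lambda_i)_y$.*

Indeed, we may assume $Y$ smooth. The covectors of $Y$ whose pull-back meets $|CC(\alpha)|$ form a conic isotropic set, so they are zero over a dense open subset. Apply (C3) there, and shrink further.

## 3. Tame functions

Let $X\subset Y\times M$ and $\alpha\in F(X)$. By (G) and Noetherian induction, the set $\bigcup_y\{y\}\times|CC(\alpha_y)|$ is constructible. Let $\Lambda(\alpha)\subset X\times_MT^*M$ be its closure.

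A *bound* for $\alpha$ is a closed conic subset of $X\times_MT^*M$ that contains $\Lambda(\alpha)$ and has isotropic fibres over $Y$. We call $\alpha$ *tame* if it lies in $\mathbb F(X\to Y)$ and has a bound. This is a version of the classical condition of having no blow-up in codimension $0$.

Tameness is local on $X$ and independent of the embedding. To see the latter, compare $M$ with $M\times M'$. Locally, $X\to M'$ extends to a holomorphic map $u(y,x)$ on $Y\times M$. In the fibre coordinates $(x,x'-u(y,x))$, the set $\Lambda(\alpha)$ for the larger embedding is $\Lambda(\alpha)\times T^*_0\mathbb C^{m'}$.

Tame functions form a group. They are stable under pull-back and, by (C2), under proper push-forward.

**Lemma 3.1.**

1. *If $\alpha\in\mathbb F(X\to Y)$ and $Y^\circ\subset Y$ is dense and constructible, then $\Lambda(\alpha)$ is the closure of $\bigcup_{y\in Y^\circ}\{y\}\times|CC(\alpha_y)|$.*
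2. *If $\alpha\in F(X)$ has a bound $\Lambda$, then $\alpha\in\mathbb F(X\to Y)$ if and only if the family $CC(\alpha_y)$ on $\Lambda$ is continuous.*

*Proof.* For 1, take a curve through a given point whose general points map to $Y^\circ$, and apply (G) and (C4).

For 2, suppose that the family is continuous. After base change to a smooth curve, Lemma 2.1(3) and (C4) give $CC(\alpha_o)=CC(\psi_o\alpha)$. So $\alpha\in\mathbb F$.

Conversely, let $\alpha\in\mathbb F$. By Lemma 2.1(2) we may assume $Y$ smooth and connected. The closure of the cycle in (G) defines a class $\zeta$ on $\Lambda$ with $\zeta_y=CC(\alpha_y)$ for general $y$. Restricting to curves and using (C4) gives this equality for all $y$. ∎

For tame $\alpha$, write $cc(\alpha)\in\mathbb H^{-2m}(\Lambda\to Y)$ for the resulting class.

If $X\to Y$ is quasi-finite, every $\omega\in\mathbb F(X\to Y)$ is tame, with bound the vector bundle $\pi:X\times_MT^*M\to X$. Thus $cc(\omega)=[\pi]\bullet\operatorname{tr}\omega$ for a class $\operatorname{tr}\omega\in\mathbb H^0(X\to Y)$ with fibres $\sum_{x\in X_y}\omega(x)[x]$.

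**Lemma 3.2.** *Tame functions belong to $\mathbb F^u$.*

A similar argument over a smooth base appears in [L, §3].

*Proof.* Fix $x\in X$ and put $y_0=f(x)$. We may assume that $X$ is closed in $M=\mathbb A^m$, and use the graph embedding in $Y\times M$. Let $\Lambda$ be a bound. Extend the given local embedding to a holomorphic map $\phi$ on a neighbourhood $U$ of $x$ in $M$, and put $\rho=|\phi|^2$.

By isotropy and curve selection, $\rho$ is locally constant on the set where $\partial\rho\in\Lambda_{y_0}$. After shrinking $U$, that set is contained in $\{x\}$, and $\rho:X\cap U\to[0,r)$ is proper.

Fix a small $\epsilon$. By compactness, $\partial\rho$ avoids $\Lambda_y$ over $\{\epsilon/2\le\rho\le\epsilon\}$ for all $y$ in a connected open neighbourhood $Y'$ of $y_0$. Put $U_\epsilon=\{\rho<\epsilon\}$ and $K=X\cap\{\rho\le\epsilon/2\}$.

Pulling back $cc(\alpha)\in H^{2m}_\Lambda(Y\times T^*M)$ by $\partial\rho$ gives a class in $H^{2m}(Y'\times(U_\epsilon,U_\epsilon\setminus K))$. Its restriction to the slice over $y$ is independent of $y$. By (C5), $\chi(U_\epsilon;\alpha_y)$ is independent of $y\in Y'$. At $y_0$ it equals $\alpha(x)$. ∎

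**Lemma 3.3.** *Let $\alpha\in\mathbb F(X\to Y)$ and let $Z\subset Y$ be closed and irreducible. There is a proper birational $Z'\to Z$, with $Z'$ smooth, over which $\alpha$ becomes tame.*

*Proof.* Apply (G) over $Z$. Choose $Z'$ so that the strict transforms $\Lambda_i'\subset Z'\times T^*M$ of the closures of the $\Lambda_i$ are flat over $Z'$. Their fibres are conic Lagrangian by (C4). Their union is a bound by Lemma 3.1(1). ∎

**Corollary 3.4.** *$\mathbb F$ is closed under products, so it is a bivariant theory.*

*Proof.* Let $\alpha\in\mathbb F(X\to Y)$, and let $Y\to C$ be a morphism to a smooth curve. It suffices to prove
$$\psi_o(\alpha\cdot f^*\beta)=\alpha_o\cdot f^*\psi_o\beta\qquad(\beta\in F(Y)).$$
The push-forwards of the functions $1_{Z'}$ from Lemma 3.3 generate $F(Y)$, and both sides commute with proper push-forward. So we may assume $\alpha$ tame.

Fix $x\in X_o$ and algebraic local embeddings of $X$ and $Y$. By Lemma 3.2 and semialgebraicity, there is $k$ such that (1) holds for all small $\epsilon$ and all $|y-f(x)|<\epsilon^k$. Compute the left side using $\rho(x')=\max(|x'-x|,|f(x')-f(x)|^{1/k})$, and apply Fubini's theorem to $f$. ∎

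### Acyclic base change

Call $\hat Y\to Y$ *acyclic* if $T\times_Y\hat Y\to T$ induces an isomorphism on cohomology, with any constant coefficients, for every $T\to Y$.

Acyclic morphisms are stable under composition and base change. Vector bundle torsors and proper bijections are acyclic. By (2) and the five lemma, acyclic pull-back is bijective on every $\mathbb H(X\to Y)$.

**Lemma 3.5.** *For each closed irreducible $Z\subset Y$, choose a proper birational $Z'\to Z$ with $Z'$ smooth. There is an acyclic $\hat Y\to Y$ such that $\hat Y$ is affine and is a finite union of closed subvarieties, each mapping to $Y$ through some $Z'$.*

*Proof.* We use Noetherian induction. Take an irreducible component $Z$ of $Y$, and a closed $W\subsetneq Y$ such that $Z'\to Y$ is an isomorphism over $Y\setminus W$. Let $\hat W\to W$ be given by induction, and let $J\to Z'$ be an affine Jouanolou torsor.

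The variety $E=J\times_Y\hat W$ is affine. A closed embedding $E\subset\mathbb A^r$ gives closed embeddings of $E$ in $J\times\mathbb A^r$ and in $\hat W\times\mathbb A^r$. Glue these two affine varieties along $E$. The result is an affine variety $\hat Y$ over $Y$ with the required closed cover.

The maps $J\times\mathbb A^r\to Z'$ and $E\to Z'_W$ are acyclic. By excision,
$$H^*(Y,W)\cong H^*(Z',Z'_W)\cong H^*(J\times\mathbb A^r,E)\cong H^*(\hat Y,\hat W\times\mathbb A^r).$$
Since $\hat W\times\mathbb A^r\to W$ is acyclic, the five lemma gives $H^*(Y)\cong H^*(\hat Y)$. The same argument applies after any base change. ∎

**Corollary 3.6.** *Finitely many bivariant functions over $Y$ become tame after a single acyclic base change.*

*Consequently, a family of homomorphisms from tame functions to $\mathbb H$ (with any coefficients) that commutes with pull-back extends uniquely to such a family on $\mathbb F$. Compatibility with push-forward is inherited. If the family respects the products whose factors and result are tame, the extension respects all products with tame left factor.*

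*Proof.* Tameness can be checked on a finite closed cover of the base. So the first claim follows from Lemmas 3.3 and 3.5, by taking fibre products.

Define the extension by $\gamma(\alpha)=(g^*)^{-1}\gamma(g^*\alpha)$, where $g$ is acyclic and $g^*\alpha$ is tame. Fibre products show that this is independent of $g$. Each asserted identity can be checked after an acyclic base change of the final target that makes all its terms tame. ∎

## 4. Polar decomposition

The next result is modelled on the polar varieties of Lê and Teissier [LT], and on the conservation of isolated vanishing cycles in families (compare [Sai]). We write $1_{\mathbb A^j}$ and $[\mathbb A^j]$ for the constant function and the orientation of $Y\times\mathbb A^j\to Y$.

**Proposition 4.1.** *Let $X\subset Y\times\mathbb A^n$, and let $\alpha\in\mathbb F(X\xrightarrow{f}Y)$ be tame. There are polynomials $h_1,\dots,h_d$ on $\mathbb A^n$ and closed subvarieties $i_j:\Sigma_j\to X$ such that $(f,h_1,\dots,h_j):\Sigma_j\to Y\times\mathbb A^j$ is quasi-finite and*
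$$\alpha=\sum_{j=0}^d i_{j*}(\omega_j\bullet1_{\mathbb A^j}),\qquad \omega_j\in\mathbb F(\Sigma_j\to Y\times\mathbb A^j).\tag{3}$$

*Proof.* Put $N=\mathbb A^n$ and $\Lambda=\Lambda(\alpha)$. We use induction on $d=\max_y\dim\{\alpha_y\ne0\}$.

If $d\le0$, then $\Lambda$ is the whole bundle $T^*N$ over the closed support of $\alpha$. That support is therefore quasi-finite over $Y$, and we are done. Now let $d>0$.

*Step 1: choice of a function.* We claim that for some polynomial $h$, the closed set
$$\Sigma=\{(y,x):d_xh\in\Lambda_y\}\subset X$$
is quasi-finite over $Y$.

Let $k=\dim Y+1$, and let $V$ be the space of polynomials of degree $\le2k-1$. Their differentials can be prescribed at any $k$ distinct points. Since $\dim\Lambda_y\le n$, the set
$$\{(h,y,x_1,\dots,x_k):\ x_i\text{ distinct},\ d_{x_i}h\in\Lambda_y\}$$
has dimension at most $\dim V+\dim Y$. Its fibre over a general $h$ thus has dimension $<k$. An infinite $\Sigma_y$ would force dimension $\ge k$. This proves the claim.

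*Step 2: a continuous family over $Y\times\mathbb A^1$.* Embed $X$ in $Y\times(\mathbb A^1\times N)$ using $s=h(x)$. For this embedding, $\alpha$ has the bound
$$\Lambda^+=\{(y;h(x),x;\sigma\,ds+\xi):\ \xi+\sigma\,d_xh\in\Lambda_y\}.$$
Let $q$ be the projection that forgets $\sigma$. Over $X\setminus\Sigma$, the cone $\Lambda^+$ contains no nonzero multiple of $ds$, so $q$ is finite on it. Hence
$$\Lambda'=q(\Lambda^+)\cup(\Sigma\times_NT^*N)\subset X\times_NT^*N$$
is closed and conic. Its fibres over $Y\times\mathbb A^1$ are isotropic, because the canonical form $\sigma\,ds+\xi\,dx$ equals $\xi\,dx$ on a level of $s$.

The fibres of $\Lambda'$ over $Y$ therefore have dimension $\le n+1$. Those of $\Sigma\times_NT^*N$ over $Y$ have dimension $\le n$. By Lemma 2.1(4), the class $-q_*cc(\alpha)$, defined over $X\setminus\Sigma$, extends uniquely to $\mathbb H^{-2n-2}(\Lambda'\to Y)$. Write this extension as
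$$\zeta\bullet[\mathbb A^1],\qquad\zeta\in\mathbb H^{-2n}(\Lambda'\to Y\times\mathbb A^1).$$

*Step 3: the corresponding function.* Each $\zeta_{y,s}$ is a conic Lagrangian cycle lying over $X_{y,s}$. Define a function $\alpha'$ on $X$ by $CC(\alpha'_{y,s})=\zeta_{y,s}$. By (C3), $\alpha'=\alpha$ outside $\Sigma$.

To see that $\alpha'$ is constructible, let $B\subset Y\times\mathbb A^1$ be an irreducible subvariety. Shrink $B$ so that it is smooth, $\Sigma_B\to B$ is finite étale (possibly empty), and (G) holds for $\alpha$ over $B$.

Then $\zeta_b-CC(\alpha_b)$ is the fibre of an algebraic cycle supported over $\Sigma_B$. This cycle has the form $\sum n_l[S_l\times_NT^*N]$, where the $S_l$ are the components of $\Sigma_B$. So $\alpha'-\alpha=\sum n_l1_{S_l}$ over $B$. Noetherian induction gives constructibility.

By Lemma 3.1(2), $\alpha'$ is a tame element of $\mathbb F(X\to Y\times\mathbb A^1)$. By Corollary 3.4, $\omega_0=\alpha-\alpha'\bullet1_{\mathbb A^1}$ belongs to $\mathbb F(X\to Y)$. It is supported on $\Sigma$, so it lies in $\mathbb F(\Sigma\to Y)$.

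*Step 4: induction.* If $Z$ is a $d$-dimensional component of the closed support of $\alpha_y$, then $T^*_ZN\subset\Lambda_y$. As $\Sigma_y$ is finite, $h$ is not constant on $Z$. Thus all $\alpha'_{y,s}$ have support of dimension $<d$. Apply the induction hypothesis to $\alpha'$. ∎

## 5. Existence

### 5.1 Construction

Let $\alpha$ be tame on $X\subset Y\times M$, with bound $\Lambda$. Let $L$ be a line bundle on $Y$, and let $\pi:E\to X$ be the vector bundle $L\otimes T^*M$.

Since $\Lambda$ is conic, it defines a closed set $\Lambda_L\subset E$. Since continuity is local, the cycles $CC(\alpha_y)$ define a class $cc_L(\alpha)\in\mathbb H^{-2m}(\Lambda_L\to Y)$. Its image in $\mathbb H^{-2m}(E\to Y)$ is
$$[\pi]\bullet e_L(\alpha)\quad\text{for a unique }e_L(\alpha)\in\mathbb H^0(X\to Y).$$
By Lemma 2.1(1), $e_L$ is independent of the bound, is additive, and commutes with base change.

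Let $p:X\to X'$ be proper over $Y$, with $X'\subset Y\times M'$. Suppose that $p$ is induced by a smooth map $M\to M'$. This can always be arranged by replacing $M$ with $M\times M'$. We get a correspondence $E\xleftarrow{i}p^*E'\xrightarrow{\tilde p}E'$, and
$$cc_L(p_*\alpha)=\tilde p_*i^!cc_L(\alpha),$$
where $i^!$ is multiplication by the Thom class of the subbundle. Indeed, both sides are classes on the twisted bound $\tilde p(i^{-1}\Lambda_L)$, and their fibres agree by (C2).

The class $i^![\pi]$ is the orientation of $p^*E'\to X$. So the projection formula gives $e_L(p_*\alpha)=p_*e_L(\alpha)$. Taking $p=\mathrm{id}$ and the two projections of $M\times M'$ shows that $e_L$ is independent of the embedding.

Now pull $\alpha$ back to $Y\times\mathbb P^k$ with $k\ge m$. Take $L=\mathcal O(-1)$ and $u=c_1(\mathcal O(1))$. By (2) and the Künneth formula,
$$e_L(\alpha)=\sum_{j=0}^m u^j\gamma_j(\alpha),\qquad\gamma_j(\alpha)\in\mathbb H^{-2j}(X\to Y),$$
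and the $\gamma_j(\alpha)$ are independent of $k$. Define
$$\gamma(\alpha)=\sum_j\gamma_j(\alpha).$$
By Corollary 3.6, $\gamma$ extends additively to $\mathbb F$ and commutes with pull-back and proper push-forward. Taking $M=pt$ gives $\gamma(1_{\mathrm{id}})=1$.

### 5.2 Three special products

For smooth $p$, put $\tau_p=c(T_p)\bullet[p]$.

**Lemma 5.1.** *If $p:X'\to X$ is a base change of a smooth morphism $N'\to N$ of smooth varieties, then $\gamma(1_p\bullet\alpha)=\tau_p\bullet\gamma(\alpha)$. Moreover, $\gamma(1_f)=\tau_f$ for every smooth $f$.*

*Proof.* We may assume that $\alpha$ is tame and that $p$ has constant relative dimension $r$. Use the ambient varieties $M\times N'$ and $M\times N$. We get a subbundle $i:p^*E\to E'$ with quotient $L\otimes T_p^*$, and a smooth map $\tilde p:p^*E\to E$.

Comparing fibres by (C2) gives
$$cc_L(1_p\bullet\alpha)=(-1)^ri_*([\tilde p]\bullet cc_L(\alpha)).$$
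The class of a subbundle is the top Chern class of the quotient. Therefore
$$e_L(1_p\bullet\alpha)=c_r(T_p\otimes L^{-1})\bullet[p]\bullet e_L(\alpha).$$
Since $c_r(T_p\otimes\mathcal O(1))=\sum_j u^jc_{r-j}(T_p)$, the first claim follows.

For smooth $f$ of relative dimension $r$, the relative conormal bundle of $X\subset Y\times M$ is a bound for $1_f$. The class $cc_L(1_f)$ is $(-1)^r$ times the orientation over $Y$ of this bundle twisted by $L$. The quotient bundle is $L\otimes T_f^*$, so the same computation applies. ∎

In particular, $\gamma$ is normalized.

**Lemma 5.2.** *If $Y\to Z$ is quasi-finite, $\omega\in\mathbb F(Y\to Z)$ and $\alpha\in\mathbb F(X\to Y)$, then $\gamma(\alpha\bullet\omega)=\gamma(\alpha)\bullet\operatorname{tr}\omega$.*

*Proof.* After an acyclic base change of $Z$, the function $\alpha\bullet\omega$ is tame. By the projection formula, we may then replace $Y$ with the closure of $\{\omega\ne0\}$.

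Choose $Y\subset Z\times N$ and $X\subset Y\times M$. Then
$$CC((\alpha\bullet\omega)_z)=\sum_{y\in Y_z}\omega(y)\,[T_y^*N]\times CC(\alpha_y).\tag{4}$$
By Lemma 3.1(1), $\Lambda(\alpha\bullet\omega)=\Lambda(\alpha)\times_NT^*N$. Hence $\alpha$ is tame as well.

Let $L$ be a line bundle on $Z$, and let $\pi_N$ be the projection of the bundle $L\otimes T^*N$ over $\Lambda(\alpha)_L$. By (4) and Lemma 2.1(1),
$$cc_L(\alpha\bullet\omega)=[\pi_N]\bullet cc_L(\alpha)\bullet\operatorname{tr}\omega .$$
So $e_L(\alpha\bullet\omega)=e_L(\alpha)\bullet\operatorname{tr}\omega$. The same identity over $Z\times\mathbb P^k$ proves the lemma. ∎

**Lemma 5.3.** *For $\alpha\in\mathbb F(X\to Z\times\mathbb A^1)$, we have $\gamma(\alpha\bullet1_{\mathbb A^1})=\gamma(\alpha)\bullet[\mathbb A^1]$.*

*Proof.* Let $X\subset P=Z\times\mathbb A^1\times M$. Under (2), we must show that $\gamma(\alpha)$ and $\gamma(\alpha\bullet1_{\mathbb A^1})$ are the same element of $H^*_X(P)$.

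Consider
$$\tilde\alpha(z,s,t;w,x)=\alpha(z,s+tw,x)$$
over the base $B=Z\times\mathbb A^1_s\times\mathbb A^1_t$, with ambient variety $\mathbb A^1_w\times M$. It lives on the corresponding preimage $\tilde X$ of $X$. It is a pull-back of $\alpha$ multiplied by $1_{\mathbb A^1}$, so it belongs to $\mathbb F(\tilde X\to B)$.

Restrict $\gamma(\tilde\alpha)\in H^*_{\tilde X}(B\times\mathbb A^1_w\times M)$ to $w=0$. This gives a class in $H^*_{X\times\mathbb A^1_t}(P\times\mathbb A^1_t)$. Its restrictions to $t=0$ and $t=1$ agree by homotopy invariance.

At $t=0$ we have $\tilde X=X\times\mathbb A^1_w$, and Lemma 5.1 identifies the restriction with $\gamma(\alpha)$. At $t=1$, the coordinate $w'=s+w$ identifies $\tilde\alpha$ with the pull-back of $\alpha\bullet1_{\mathbb A^1}$ along $Z\times\mathbb A^1_s\to Z$. So that restriction is $\gamma(\alpha\bullet1_{\mathbb A^1})$. ∎

### 5.3 All products

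Let $\alpha\in\mathbb F(X\to Y)$ and $\beta\in\mathbb F(Y\to Z)$.

First suppose that $Y\subset Z\times\mathbb A^n$. After an acyclic base change of $Z$, we can write $\beta=\sum_j i_{j*}(\omega_j\bullet1_{\mathbb A^j})$ as in (3). Let $i'_j:X\times_Y\Sigma_j\to X$ be the inclusion. Lemmas 5.2 and 5.3 and the projection formula give
$$\gamma(\alpha\bullet\beta)=\sum_j i'_{j*}\big(i_j^*\gamma(\alpha)\bullet\operatorname{tr}\omega_j\bullet[\mathbb A^j]\big)=\gamma(\alpha)\bullet\sum_j i_{j*}\big(\operatorname{tr}\omega_j\bullet[\mathbb A^j]\big).$$
Taking $\alpha=1_{\mathrm{id}}$ shows that the last sum is $\gamma(\beta)$. So $\gamma(\alpha\bullet\beta)=\gamma(\alpha)\bullet\gamma(\beta)$.

In general, let $Y\subset Z\times N$. Pull an affine Jouanolou torsor of $N$ back to $p:Y'\to Y$ and $p':X'\to X$. The first case applies to $Y'$, and $1_{p'}\bullet\alpha\bullet\beta=p^*\alpha\bullet(1_p\bullet\beta)$. By Lemma 5.1 and commutativity,
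$$\tau_{p'}\bullet\gamma(\alpha\bullet\beta)=p^*\gamma(\alpha)\bullet\tau_p\bullet\gamma(\beta)=\tau_{p'}\bullet\gamma(\alpha)\bullet\gamma(\beta).$$
Left multiplication by $\tau_{p'}$ is injective. Hence $\gamma$ is a bivariant Chern class. ∎

## 6. Uniqueness

Let $A$ be $\mathbb Z$ or a field. We use the same symbol for an integral class and its image with coefficients in $A$.

**Theorem 6.1.** *Let $\gamma'$ be a normalized family of homomorphisms from tame functions to bivariant homology with coefficients in $A$. Suppose that it commutes with pull-back, proper push-forward, and those products whose factors and result are tame. Then $\gamma'=\gamma$.*

Every function becomes tame after an acyclic pull-back, and tame functions lie in $\mathbb F^u$. So this theorem implies all the uniqueness statements in Theorems A and B.

We first prove its topological ingredient.

**Lemma 6.2.** *Let $\Theta_n:H^{2n}(K;\mathbb Z)\to H^*(K;A)$, for $n\ge1$, be additive natural operations on finite CW complexes. Suppose that $\Theta_{m+n}(xy)=\Theta_m(x)\Theta_n(y)$, and that $\Theta_1(u)=u$ for the hyperplane class of every $\mathbb{CP}^k$. Then $\Theta_n(x)=x$ for all $x$.*

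*Proof.* On $K\times S^2$ we have $\Theta_{n+1}(x\times u)=\Theta_n(x)\times u$. So the components that raise degree by $j$ commute with double suspension. They define a class $\Theta^j\in H^j(H\mathbb Z;A)$, where $H\mathbb Z$ is the Eilenberg–Mac Lane spectrum. We have $\Theta^j=0$ for $j<0$ and $\Theta^0=1$.

By Cartan's computation [C] (see also [K]), $H^j(H\mathbb Z;\mathbb Z)$ is a finite direct sum of groups of prime order for $j>0$. This settles fields of characteristic $0$.

Let $A$ have characteristic $p$. The ring $R=H_*(H\mathbb Z;\mathbb F_p)$ is a subring of the dual Steenrod algebra. By Milnor [M], that algebra is
$$\mathbb F_p[\xi_1,\xi_2,\dots]\otimes\Lambda(\tau_0,\tau_1,\dots)\quad(p\text{ odd}),\qquad\mathbb F_2[\xi_1,\xi_2,\dots]\quad(p=2).$$
The image of $\widetilde H_{*+2}(\mathbb{CP}^\infty;\mathbb F_p)\to R$ contains $\eta_i=\xi_i$ for odd $p$, and $\eta_i=\xi_i^2$ for $p=2$. Consequently, for every homogeneous $z\in R$ of positive degree, $z^p$ is a polynomial in the $\eta_i$ without constant term.

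For homogeneous $z$, put $e(z)=\langle\Theta^{\deg z},z\rangle\in A$. The product of $R$ is induced by the maps representing cup products. So multiplicativity gives $e(zz')=\pm e(z)e(z')$. The hypothesis on $\Theta_1$ gives $e(\eta_i)=0$. Hence $e(z)^p=0$, and so $e(z)=0$, in positive degrees. Thus $\Theta^j=0$ for $j>0$.

Finally let $A=\mathbb Z$ and $j>0$. By the previous case, $\Theta^j$ vanishes modulo every prime, so it is divisible by every prime. Cartan's result now gives $\Theta^j=0$. ∎

*Proof of Theorem 6.1.* Extend $\gamma'$ to $\mathbb F$ by Corollary 3.6, and put $\delta=\gamma'-\gamma$. Every product used below has a tame left factor.

**Step 1: reduction to quasi-finite maps.** Over a point, $\delta=0$ by normalization and resolution of singularities. If $Y$ is smooth and $\alpha$ is tame, then
$$\delta(\alpha)\bullet(c(TY)\cap[Y])=\delta(\alpha\bullet1_{Y\to pt})=0,$$
so $\delta(\alpha)=0$. This is Yokura's argument [Y]. In particular, $\gamma'(1_p)=\tau_p$ whenever $p$ is a base change of a smooth morphism of smooth varieties.

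For such $p$ we get $\delta(1_p\bullet\alpha)=\tau_p\bullet\delta(\alpha)$. Using a Jouanolou torsor and an acyclic base change, we may therefore assume that $\alpha$ is tame and $X\subset Y\times\mathbb A^n$ with $n\ge1$. Then (3) gives
$$\delta(\alpha)=\sum_j i_{j*}(\delta(\omega_j)\bullet[\mathbb A^j]).$$
It remains to prove $\delta(\omega)=0$ for $\omega\in\mathbb F(X\to Y)$, where $X\subset Y\times\mathbb A^n$ is quasi-finite over $Y$.

**Step 2: removal of supports.** Let $W_n(Y)\subset\mathbb F(Y\times\mathbb A^n\to Y)$ consist of the functions whose closed support is quasi-finite over $Y$. By (2), the total group $\mathbb H(Y\times\mathbb A^n\to Y)$ is $H^*(Y)$. So $\gamma'$ and $\gamma$ define maps
$$\theta:W_n(Y)\to H^*(Y;A),\qquad\operatorname{cl}:W_n(Y)\to H^{2n}(Y;\mathbb Z).$$
Both are additive and natural in $Y$. Both turn the fibrewise exterior product $W_m(Y)\times W_n(Y)\to W_{m+n}(Y)$ into the cup product.

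We claim that it suffices to prove $\theta=\operatorname{cl}$ over all bases. Assume this equality, take $\omega$ as at the end of Step 1, and put $P=Y\times\mathbb A^n$. Define
$$D=\{(y,v,t,t')\in P\times\mathbb A^2:\ tt'=0\}\setminus(X\times\{(0,0)\}),$$
$$\tilde X=\{(y,v,t,t';w)\in D\times\mathbb A^n:\ t'=0,\ (y,v+tw)\in X\}.$$
The closed set $\tilde X$ lies over the open set $\{t\ne0\}=P\times\mathbb C^*$ of $D$. There it is a base change of $X\to Y$, in the coordinate $v+tw$. Hence $\tilde\omega=\omega(y,v+tw)$ belongs to $\mathbb F(\tilde X\to D)$.

Restrict $\delta(\tilde\omega)\in H^*_{\tilde X}(D\times\mathbb A^n)$ to $w=0$. We get a class $a\in H^*_S(D)$, where $S=X\times\mathbb C^*$. On $P\times\mathbb C^*$, it is the pull-back of $\delta(\omega)\in H^*_X(P)$. Its image in $H^*(D)$ is $\theta(\tilde\omega)-\operatorname{cl}(\tilde\omega)=0$.

Restrict further to the locus where $t$ and $t'$ are real and nonnegative, with coordinate $t-t'$. Then $D$ and $S$ become
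$$D_0=(P\times\mathbb R)\setminus(X\times\{0\}),\qquad S_0=X\times\mathbb R_{>0}.$$
By excision, $H^*_{S_0}(D_0)=H^*_X(P)$, and $a$ restricts to $\delta(\omega)$.

The complement $D_0\setminus S_0$ deformation retracts onto $P\times\{-1\}$. Since $D_0$ maps to $P$, the restriction $H^*(D_0)\to H^*(D_0\setminus S_0)$ is surjective. So $H^*_{S_0}(D_0)\to H^*(D_0)$ is injective, and $\delta(\omega)=0$. This proves the claim.

**Step 3: reduction to symmetric powers.** Put $\Pi=(\mathbb P^1)^n$ and $\partial\Pi=\Pi\setminus\mathbb A^n$. Let $\upsilon_k\in W_n(\operatorname{Sym}^k\Pi)$ assign to an effective zero-cycle its multiplicity function on $\mathbb A^n$.

We claim that, after an acyclic base change, every $\omega\in W_n(Y)$ has the form
$$\omega=a^*\upsilon_k-b^*\upsilon_k\tag{5}$$
for morphisms $a,b:Y\to\operatorname{Sym}^k\Pi$.

Over each irreducible $Z\subset Y$, take the closure in $Z\times\Pi$ of the generic support of $\omega$, and flatten it. The strict transform is finite over $Z'$. By the local Euler condition, it contains the support of $\omega$ over every point of $Z'$. By Lemma 3.5, we may thus assume that $Y$ is affine and that the closure of $\{\omega\neq0\}$ in $Y\times\Pi$ is finite over $Y$.

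Let $T\subset Y\times\mathbb P^1$ be the union of $Y\times\{\infty\}$ and the $n$ projections of this closure. It is cut out by binary forms $F_1,\dots,F_l$ over $\mathcal O(Y)$ of a common degree $e$. The form
$$\sum_{i=1}^l x_0^{(e+1)(i-1)}x_1^{(e+1)(l-i)}F_i$$
vanishes on $T$. Its coefficients are those of all the $F_i$, so it is nonzero on every fibre, as $T$ is finite over $Y$. It defines an algebraic family of effective divisors $\Delta_y$ on $\mathbb P^1$ whose supports contain $T_y$.

Define zero-cycles of degree $0$ on $\Pi$ by
$$\bar\omega_y=\sum_{x\in\mathbb A^n}\omega_y(x)\,([x_1]-[\infty])\times\dots\times([x_n]-[\infty]).$$
Their multiplicities form a constructible function, which restricts to $\omega$ on $Y\times\mathbb A^n$.

These cycles commute with limits along curves. Indeed, after a finite cover of the curve, the general support is a union of sections of $\Pi$. The local Euler condition accounts for the sections whose limit lies in $\mathbb A^n$. For the other sections, the displayed product tends to zero.

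Choose an integer $r$ exceeding the absolute values of all these multiplicities. Put $b(y)=r\Delta_y^{\times n}$ and $a(y)=\bar\omega_y+b(y)$. Both are effective of one constant degree $k$, and $b$ is a morphism.

The graph of $a$ in $Y\times\operatorname{Sym}^k\Pi$ is constructible and closed under limits along curves, so it is closed. Its projection to $Y$ is a proper bijection, hence acyclic. Over this graph $a$ is a morphism, and (5) holds.

It now suffices to prove $\theta(\upsilon_k)=\operatorname{cl}(\upsilon_k)$.

**Step 4: passage to cohomology operations.** Let $SP$ denote the infinite symmetric product, with the base point of $\Pi$ chosen in $\partial\Pi$. A continuous map $a:K\to SP(\Pi)$ from a finite complex lands in some $\operatorname{Sym}^k\Pi$. Put
$$\theta(a)=a^*\theta(\upsilon_k),\qquad\operatorname{cl}(a)=a^*\operatorname{cl}(\upsilon_k).$$
Addition and exterior product of zero-cycles are morphisms of symmetric powers. So, by Step 2, both expressions are additive and multiplicative in $a$. They vanish on maps into $SP(\partial\Pi)$, are independent of $k$, and are homotopy invariant.

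The Dold–Thom theorem [DT] gives $\pi_jSP(T)=\widetilde H_j(T)$ for a connected complex $T$. Extend a generator $S^{2n}\to SP(\Pi)$ of $\pi_{2n}=\mathbb Z$ additively to $\sigma:SP(S^{2n})\to SP(\Pi)$. The space $\Pi$ has only even cells, and $\partial\Pi$ is the complement of its top cell. Therefore
$$SP(\partial\Pi)\times SP(S^{2n})\to SP(\Pi),\qquad(b,z)\mapsto b+\sigma(z),$$
is a weak equivalence.

Thus each $a$ determines a class $z\in[K,SP(S^{2n})]=H^{2n}(K;\mathbb Z)$ with $\theta(a)=\theta(\sigma z)$ and $\operatorname{cl}(a)=\operatorname{cl}(\sigma z)$.

The natural operation $z\mapsto\operatorname{cl}(\sigma z)$ preserves degree, so it is multiplication by an integer. For the inclusion $a:\Pi\to SP(\Pi)$, the class $\operatorname{cl}(a)$ is the class of the diagonal restricted to $\Pi\times\{0\}$. This generates $H^{2n}(\Pi;\mathbb Z)$, so the integer is $\pm1$.

It follows that every class in $H^{2n}(K;\mathbb Z)$ has the form $\operatorname{cl}(a)$, and that
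$$\Theta_n(\operatorname{cl}(a))=\theta(a)$$
defines natural, additive and multiplicative operations.

For $n=1$, the base $\operatorname{Sym}^k\mathbb P^1=\mathbb P^k$ is smooth, so $\theta(\upsilon_k)=\operatorname{cl}(\upsilon_k)$ by Step 1. This class generates $H^2(\mathbb P^k)$, since it restricts to a generator on $\operatorname{Sym}^1\mathbb P^1$. Hence $\Theta_1(u)=u$.

Lemma 6.2 now gives $\theta(a)=\operatorname{cl}(a)$ for all $a$. Taking $K=\operatorname{Sym}^k\Pi$ finishes the proof. ∎

## 7. Two examples

### Non-uniqueness over $\mathbb Z[i]$

Let $Q=\beta\,Sq^2$ be the stable integral operation of degree $3$, with $\beta$ the integral Bockstein. It satisfies $2Q=0$. It is a derivation by the Cartan formula, because $Sq^1$ vanishes on integral classes.

Define $\mathbb H$ by embeddings in $Y\times\mathbb R^k$, as in [FM, §3.1]. Its three operations are then composites of restriction, excision, suspension and cup product. So $Q$ acts on $\mathbb H$, commutes with pull-back and push-forward, and is a derivation for $\bullet$.

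Having odd degree, $Q$ kills Chern classes and Thom classes of stably complex bundles. It therefore kills $c(TX)\cap[X]$ for smooth $X$. Since $(1+i)^2=2i$ and $2Q=0$,
$$\gamma+(1+i)\,Q\gamma$$
is a bivariant Chern class with coefficients in $\mathbb Z[i]$.

It differs from $\gamma$. Indeed, $Q$ is nonzero on the fundamental class of $K(\mathbb Z,4)$, where it reduces to $Sq^3$. By Step 4 of §6, every class of degree $4$ on a finite complex is a pull-back of some $\operatorname{cl}(\upsilon_k)$ with $n=2$. So $Q\operatorname{cl}(\upsilon_k)\ne0$ for some $k$. This completes the proof of Theorem B. ∎

### The uniform condition is not closed under products

Define $f:\mathbb A^3\to\mathbb A^3$ and $g:\mathbb A^3\to\mathbb A^2$ by
$$f(x,s,b)=(a,b,s')=(x^2-bs,\ b,\ s-2x),\qquad g(a,b,s')=(a,b).$$
Since $(x-b)^2=a+bs'+b^2$, the map $f$ is a double cover ramified along $x=b$. Thus $\alpha=1+1_{\{x=b\}}$ and $1_g$ are tame, and both lie in $\mathbb F^u$.

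Fix $\epsilon>0$. Take $b>0$ small and $a=-b(\epsilon-b/2)$. The fibre of $gf$ over $(a,b)$ is the $x$-line. Its intersection with the standard $\epsilon$-ball is the preimage, under $v=x^2/b$, of the convex set
$$\{v:\ b|v|+|v+\epsilon-b/2|^2+b^2<\epsilon^2\}.$$
This set contains $0$ but not $b$. So the intersection is a disc missing the point $x=b$, and its weighted Euler characteristic is $1$.

However, $\alpha(0)=2$, and $(a,b)\to0$ as $b\to0$. Hence $\alpha\bullet1_g$ lies in $\mathbb F$ but not in $\mathbb F^u$.
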